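# Asymptotically harmonic manifolds without the Einstein hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify homogeneous asymptotically harmonic manifolds, removing the Einstein hypothesis from Heber's theorem. The main step does not use homogeneity: an asymptotically harmonic manifold of rank one with Ricci curvature bounded below is Einstein, and in odd dimensions it is harmonic. We also prove that every asymptotically harmonic Hadamard manifold is harmonic.

## 1. Introduction

Throughout, $M^n$ ($n\ge2$) is a complete, simply connected Riemannian manifold without conjugate points. For a unit vector $v\in S_x\subset T_xM$, let $U_r(v)$ be the Hessian of $d(\cdot,\gamma_v(r))$ at $x$, restricted to $v^\perp$. As $r\to\infty$ it decreases to a limit $U(v)$.

The manifold is *asymptotically harmonic* if $\operatorname{tr}U$ is a constant $h\ge0$. It has *rank one* if $D(v)=U(v)+U(-v)\ge0$ is invertible for some $v$. It is *harmonic* if small geodesic spheres have constant mean curvature. A harmonic $M$ is both Einstein and asymptotically harmonic.

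**Previous results.** For asymptotically harmonic $M$, the best results I know are the following.

* If $M$ is homogeneous **and Einstein**, it is flat, rank one symmetric, or a Damek–Ricci space (Heber [H, Theorem 1.1]).
* If $M$ has a **compact quotient** and negative curvature, it is symmetric (Foulon–Labourie [FL], Benoist–Foulon–Labourie [BFL], Besson–Courtois–Gallot [BCG]). Zimmer [Z] weakened the curvature assumption, keeping the compact quotient.
* If $n=3$, it has constant curvature ([HKS], [SS], [KPS]).
* If $R$ and $\nabla R$ are bounded, rank one is equivalent to Gromov hyperbolicity, to the Anosov property, and to purely exponential volume growth (Knieper–Peyerimhoff [KP]).

The preprint [S] asserts flatness whenever $h=0$. We do not use it.

**New results.**

**Theorem A.** *Every homogeneous asymptotically harmonic manifold is flat, a rank one symmetric space of noncompact type, or a nonsymmetric Damek–Ricci space.*

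**Theorem B.** *Every asymptotically harmonic manifold of rank one with Ricci curvature bounded below is Einstein. If its dimension is odd, it is harmonic.*

**Theorem C.** *Every asymptotically harmonic manifold of nonpositive sectional curvature is harmonic. It is flat or has rank one.*

Theorems B and C assume neither homogeneity nor a compact quotient. Harmonic manifolds of dimension at most five are locally two-point homogeneous (see [N]). So Theorem C also shows that, up to scale, the asymptotically harmonic Hadamard manifolds with $n\le5$ are $\mathbb R^n$, $\mathbb RH^n$ and $\mathbb CH^2$. I do not know whether the parity restriction in Theorem B can be removed.

**Method.** We show that all heat coefficients are radial at large distances, up to exponentially small errors. The unitary group $e^{iT\Delta}$ moves the short-time heat kernel out to such distances. This turns information at infinity into local curvature identities.

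Long-time parametrices on manifolds without conjugate points go back to Bérard [B]. Ricci curvature is read off from derivatives of the heat kernel in [BBG]. Section 7 establishes a Plancherel formula of the type known for harmonic manifolds [BKP].

## 2. Preliminaries

From now on $M$ is asymptotically harmonic, $\Delta=\operatorname{div}\nabla$, and $\phi^t$ is the geodesic flow. Positive constants $c,C,\delta$ may change from line to line.

The Busemann functions $b_v(y)=\lim_{r\to\infty}(d(y,\gamma_v(r))-r)$ satisfy $|\nabla b_v|=1$ and $\Delta b_v=h$ [H, Remark 2.2], so they are smooth. The vector $w=-\nabla b_v(y)$ is the limit of the directions from $y$ to $\gamma_v(r)$. We have $b_w=b_v-b_v(y)$: the triangle inequality gives "$\ge$", with equality at $y$, and the maximum principle applies.

Along a geodesic put $U_\pm=U(\pm\dot\gamma)$. Both $U_-$ and $-U_+$ solve the Riccati equation $A'+A^2+R(\cdot,\dot\gamma)\dot\gamma=0$. Taking traces gives
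$$\operatorname{Ric}(v,v)=-\operatorname{tr}U(v)^2\le0.\tag{1}$$
If $A_1,A_2$ are symmetric Riccati solutions and $J'=A_1J$, differentiation gives
$$\langle(A_1-A_2)J,J\rangle'=|(A_1-A_2)J|^2.\tag{2}$$

We quote three results.

**(F1)** [H, Propositions 2.3, 2.4 and Corollary 2.6] If $M$ is homogeneous, it is a solvable Lie group $S$ with a left invariant metric. Put $\mathfrak n=[\mathfrak s,\mathfrak s]$. For every unit $X\perp\mathfrak n$ we have $h=\sum|\operatorname{Re}\sigma|$, summed over the eigenvalues of $\operatorname{ad}_X$. If $h>0$, then $\mathfrak n$ has codimension one. These statements do not assume the Einstein condition.

**(F2)** [KP, Theorems 1.3 and 1.5] If $R$ and $\nabla R$ are bounded, then $\det D$ is constant. Moreover $M$ has rank one if and only if it is Gromov hyperbolic, and then $D\ge c>0$.

For the third, write $\rho=d(x,\cdot)$ and $Z=\nabla\rho$. Derivatives of functions of $(x,y)$ act on $y$ unless stated otherwise. In polar coordinates about $x$ the volume form is $\Theta\,dr\,dv$, and $\Theta(x,y)$ is symmetric. The heat coefficients $u_j=u_0a_j\in C^\infty(M\times M)$ are defined by
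$$u_0=\rho^{(n-1)/2}\Theta^{-1/2},\qquad a_0=1,\qquad(\rho Z+j+1)a_{j+1}=\widetilde\Delta a_j,\tag{3}$$
where $\widetilde\Delta a=u_0^{-1}\Delta(u_0a)$.

**(F3)** [M], [Az], [BA] On a complete manifold, locally uniformly off the cut locus (which is empty here), the heat kernel has the expansion
$$p_t(x,y)=(4\pi t)^{-n/2}e^{-d(x,y)^2/4t}\Big(\sum_{j\le N}t^ju_j(x,y)+O(t^{N+1})\Big).$$
It can be differentiated term by term. Since $p_t$ is symmetric, so are the $u_j$.

**Lemma 1.** *If $\operatorname{Ric}$ is bounded below, then $\nabla^kR$ and $\nabla^{k+1}b_v$ are bounded for every $k\ge0$, uniformly in $v$.*

*Proof.* By (1), $|\operatorname{Ric}|$ is bounded, and the injectivity radius is infinite. By [A] there are harmonic coordinates on balls of uniform radius in which $g$ is uniformly elliptic and bounded in $C^{1,\alpha}$. We may assume $g_{ij}=\delta_{ij}$ at the centre.

Suppose $g$ is bounded in $C^{k,\alpha}$. Since $g^{ij}\partial_i\partial_jb_v=h$, Schauder estimates bound $db_v$ in $C^{k+1,\alpha}$ on smaller balls. Take the Busemann functions whose gradients at the centre are $e_i$ and $(e_i+e_j)/\sqrt2$, $i<j$. Their equations $g^{ij}\partial_ib\,\partial_jb=1$ form a linear system for the $g^{ij}$, uniformly invertible on a ball of uniform radius. Hence $g$ is bounded in $C^{k+1,\alpha}$ there. Induction finishes the proof. ∎

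Along geodesics from $x$, the operator $W=\nabla^2\rho|_{Z^\perp}$ is a Riccati solution with $W\ge U_-$. In the situation of Lemma 1, $W$ is therefore bounded below, and by comparison it is bounded on $\{\rho\ge1\}$. In particular $(d\exp_x)^{-1}$ is uniformly bounded on balls of any fixed radius. Thus $d^2$, $\log u_0$ and the $u_j$ have bounded derivatives of all orders, in both variables, on each set $\{d\le r_0\}$.

## 3. Radial behaviour at infinity

In Sections 3 and 4 we assume the hypotheses of Theorem B. By Lemma 1 and (F2), $D\ge c>0$. In particular $h>0$.

**Lemma 2.** *The following estimates hold uniformly.*

(a) *A perpendicular Jacobi field with $J(0)=0$ satisfies $|J(s)|\le Ce^{-\delta(r-s)}|J(r)|$ for $1\le s\le r$.*

(b) *$0\le\Delta\rho-h\le Ce^{-\delta\rho}$ for $\rho\ge1$.*

(c) *Let $v\in S_x$, $d(x,y)\le1$ and $r\ge3$. The angle between $x$ and $y$ seen from $\gamma_v(r)$ is $O(e^{-\delta r})$, and*
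$$d(y,\gamma_v(r))=r+b_v(y)+O(e^{-\delta r}).$$

*Proof.* Apply (2) to $(W,-U_+)$. Since $c\le W+U_+\le C$ for $\rho\ge1$, the quantity $\langle(W+U_+)J,J\rangle$ is comparable to $|J|^2$ and has logarithmic derivative at least $c$. This proves (a).

The pair $(U_-,-U_+)$ shows in the same way that solutions of $J'=U_-J$ grow exponentially. For these solutions, the pair $(U_-,W)$ shows that $\langle(W-U_-)J,J\rangle\ge0$ is nonincreasing. Hence $0\le W-U_-\le Ce^{-\delta\rho}$, which gives (b).

By (a), radial projection onto the unit tangent sphere at $\gamma_v(r)$ has differential $O(e^{-\delta r})$ along the segment $[x,y]$. This bounds the angle $\alpha$ in (c). Now integrate $\frac d{dr}(d(y,\gamma_v(r))-r)=\cos\alpha-1$. ∎

Let $\mathcal B$ be the class of families of functions or tensors $f(x,\cdot)$ on $\{\rho\ge1\}$ that are bounded together with each covariant derivative, uniformly in $x$. Let $\mathcal N\subset\mathcal B$ consist of those that are $O(e^{-\delta\rho})$ for some $\delta>0$. By interpolation on balls of fixed radius, $\mathcal N$ is closed under differentiation.

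Call $f(x,y)$ *tame* if it is bounded, with all derivatives in both variables, on each set $\{1\le d\le r_0\}$.

**Lemma 3.** *We have $Z\in\mathcal B$. If $f$ is tame and $Zf\in\mathcal B$, then $\nabla f\in\mathcal B$.*

*Proof.* Let $T$ be a covariant $k$-tensor, $k\ge1$, bounded on $\{\rho=1\}$. Suppose that the Lie derivative $\mathcal L_ZT$ and all contractions of $T$ with $Z$ are bounded. Then $T$ is bounded. Indeed, for Jacobi fields as in Lemma 2(a) with $|J_i(r)|=1$,
$$\tfrac d{ds}T(J_1,\dots,J_k)=(\mathcal L_ZT)(J_1,\dots,J_k)=O(e^{-\delta(r-s)}),$$
and we integrate over $[1,r]$.

Apply this inductively to $T_k=\nabla^k\rho$. We know that $T_1$ and $T_2$ are bounded. For $k\ge3$, differentiate $|\nabla\rho|^2=1$ a total of $k$ times and commute derivatives. This expresses
$$\mathcal L_ZT_k=\nabla_ZT_k+\sum_iT_k(\dots,\nabla_{(\cdot)}Z,\dots)$$
as a polynomial in $T_1,\dots,T_{k-1}$ and the tensors $\nabla^jR$. Differentiating $k-1$ times does the same for the contractions of $T_k$ with $Z$. Thus $Z\in\mathcal B$.

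Similarly, $\mathcal L_Z\nabla^kf$ equals $\nabla^k(Zf)$, and each contraction of $\nabla^kf$ with $Z$ equals $\nabla^{k-1}(Zf)$, up to terms linear in $\nabla f,\dots,\nabla^{k-1}f$ with bounded coefficients. Induction gives the second claim. ∎

In particular $\Delta\rho-h\in\mathcal N$, and $\mathcal N$ is stable under multiplication by powers of $\rho$.

**Lemma 4.** *If $f$ is tame and symmetric and $Zf\in\mathcal N$, then $f\in\mathbb R+\mathcal N$.*

*Proof.* Integration gives $f(x,\gamma_v(r))=q(v)+O(e^{-\delta r})$. By tameness, $q$ is a uniform limit of uniformly continuous functions on $SM$, so it is uniformly continuous. By Lemma 3 it suffices to show that $q$ is constant.

Symmetry gives $q(v)=\lim_{r\to\infty}q(-\phi^rv)$. Hence $q$ is flow invariant, and then $q(v)=q(-v)$.

Let $v\in S_x$ and $d(x,y)\le1$. The geodesics from $x$ and $y$ to $\gamma_v(r)$ meet at an angle tending to zero. Flow invariance and uniform continuity therefore give
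$$q(-\nabla b_v(y))=q(v).\tag{4}$$

Let $\Sigma$ be a small closed disc about $x$ in $\{b_v=0\}$. The function $b_{-v}|_\Sigma=(b_v+b_{-v})|_\Sigma$ has a strict minimum at $x$, with Hessian $D(v)>0$. By Lemma 2(c), $b_w|_\Sigma$ depends continuously on $w\in S_x$ in the uniform norm. So for $w$ near $-v$ it has an interior minimum at some $y$.

At that point $\nabla b_w=\pm\nabla b_v$. The sign is negative, because $\Sigma$ is small and the Hessians are bounded. Now (4) and evenness give $q(w)=q(-v)$. Thus $q$ is locally constant on each $S_x$. Being flow invariant, it is constant on $SM$. ∎

**Proposition 5.** *We have $\log\Theta-h\rho\in\mathbb R+\mathcal N$. For each $j$ there is a function $\alpha_j$ on $[1,\infty)$, bounded with all its derivatives, such that $a_j-\alpha_j(\rho)\in\mathcal N$. The functions $a_j$ and $\widetilde\Delta a_j$ are bounded on $M\times M$.*

*Proof.* Since $Z\log\Theta=\Delta\rho$, the first claim follows from Lemma 4.

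Let $\mathcal A$ be the class of functions in $\alpha(\rho)+\mathcal N$ with $\alpha\in C_b^\infty[1,\infty)$. We have
$$\log u_0\in\tfrac{n-1}2\log\rho-\tfrac h2\rho+\mathbb R+\mathcal N,\qquad\Delta\rho\in h+\mathcal N.$$
Hence $\widetilde\Delta\mathcal A\subset\mathcal A$.

Suppose $a_j\in\mathcal A$, and write $\widetilde\Delta a_j\in\beta(\rho)+\mathcal N$. The function
$$f=\rho^{j+1}a_{j+1}-\int_1^\rho s^j\beta(s)\,ds$$
is tame and symmetric, and $Zf\in\mathcal N$ by (3). So $f\in c_0+\mathcal N$ for a constant $c_0$. Put
$$\alpha_{j+1}(r)=r^{-j-1}\Big(c_0+\int_1^rs^j\beta(s)\,ds\Big).$$
This function is bounded, and so are its derivatives, since $r\alpha_{j+1}'=\beta-(j+1)\alpha_{j+1}$. Thus $a_{j+1}\in\mathcal A$. Boundedness near the diagonal was noted after Lemma 1. ∎

## 4. Proof of Theorem B

Fix $x$ and write $B_r=B_r(x)$. Let $\mathcal S_x$ be the space of functions on $B_1$ of the form
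$$f_\psi(y)=\int_{S_x}e^{-hb_v(y)/2}\,\psi(b_v(y))\,dv,\qquad\psi\in C^\infty(\mathbb R)\text{ even}.$$
For a homogeneous harmonic polynomial $Y$ of degree $m\ge1$ on $T_xM$, define
$$Pf=Y(\partial)(f\circ\exp_x)(0).$$
We call $P$ a *harmonic functional*. It kills constants. Since $Y$ is harmonic, it also kills $\rho^2f$ for every smooth $f$.

**Lemma 6.** *There is a polynomial $Q$ of degree at most $m/2$, with $Q(0)=0$, such that $Pf=(Q(\Delta)f)(x)$ for all $f\in\mathcal S_x$.*

*Proof.* Since $b_v(x)=0$, the number $Pf_\psi$ is a fixed linear combination of the $\psi^{(2k)}(0)$ with $2k\le m$. Also
$$(\Delta+h^2/4)f_\psi=f_{\psi''},\qquad f_\psi(x)=|S^{n-1}|\,\psi(0).$$
This gives $Q$. To get $Q(0)=0$ it suffices to show that $1\in\mathcal S_x$.

By Proposition 5, $\Theta\sim c_1e^{h\rho}$ uniformly, with $c_1>0$. Compute $\lim_{r\to\infty}e^{-hr}\operatorname{vol}B_r(y)$ in polar coordinates about $y$, and then about $x$ using Lemma 2(c). Comparing the results gives
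$$|S^{n-1}|=\int_{S_x}e^{-hb_v(y)}dv$$
(compare [KP2]). So $\psi(b)=\cosh(hb/2)$ yields a nonzero constant $f_\psi$. ∎

Put $E(t)=Pp_t(x,\cdot)-Q(\partial_t)p_t(x,x)$. By (F3), and because $P$ kills multiples of $\rho^2$,
$$(4\pi)^{n/2}E(t)\sim\sum_j(Pu_j)\,t^{j-n/2}-Q(\partial_t)\sum_ju_j(x,x)\,t^{j-n/2}.\tag{5}$$

**Proposition 7.** *Only nonnegative integer powers of $t$ occur in (5).*

*Proof.* We show that for every $k\ge1$,
$$E^{(2k)}(t)=O(t^{-k-n/4-m-2})\qquad(t\to0).\tag{6}$$
This suffices. If $t^\beta$ were the first power in (5) with $\beta\notin\{0,1,2,\dots\}$, then $|E^{(2k)}(t)|\asymp t^{\beta-2k}$ for large $k$, contradicting (6).

Fix $k$. Let $\tau=t+iT$ with $t>0$ and $|\tau|\le3$, and let $y\in B_1$.

*Step 1: a parametrix in complex time.* For $N>n$ define
$$K^y_\tau=(4\pi\tau)^{-n/2}e^{-d(y,\cdot)^2/4\tau}\sum_{j\le N}\tau^ju_j(y,\cdot),\qquad p_\tau^y=e^{iT\Delta}p_t(y,\cdot).$$
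By (3),
$$(\partial_\tau-\Delta)K_\tau^y=-(4\pi\tau)^{-n/2}e^{-d^2/4\tau}\,\tau^Nu_0\widetilde\Delta a_N.$$
In polar coordinates about $y$ we have $u_0^2\,d\mathrm{vol}=r^{n-1}dr\,dv$, and $|e^{-r^2/4\tau}|^2=e^{-tr^2/2|\tau|^2}$. Proposition 5 therefore gives, in $L^2(M)$,
$$\|K_\tau^y\|\le Ct^{-n/4},\qquad\|(\partial_\tau-\Delta)K_\tau^y\|\le C|\tau|^Nt^{-n/4}.$$
As $M$ is complete, $K^y_\tau$ lies in the domain of $\Delta$. Also $K_s^y\to\delta_y$ as $s\downarrow0$. Duhamel's formula along $[0,t]$ and then along $[t,t+iT]$ gives $\|K_\tau^y-p_\tau^y\|\le C|\tau|^{N+1}t^{-n/4}$.

Both terms are holomorphic in $\tau$. Cauchy's estimate on a disc of radius $t/2$ yields, for $|\tau|\le2$,
$$\|\partial_\tau^k(K_\tau^y-p_\tau^y)\|\le C|\tau|^{N+1}t^{-k-n/4},\qquad\|\partial_\tau^kp_\tau^y\|\le Ct^{-k-n/4}.\tag{7}$$

*Step 2: replacing distances by Busemann functions.* Let $\chi$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Put
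$$g_\tau(r)=(4\pi\tau)^{-n/2}\chi(r)\,r^{(n-1)/2}e^{-r^2/4\tau}\sum_{j\le N}\tau^j\alpha_j(r).$$
For $z=\gamma_v(r)$ with $v\in S_x$, define
$$\widetilde K_\tau^y(z)=\Theta(x,z)^{-1/2}e^{-hb_v(y)/2}g_\tau(r+b_v(y)).$$
For $r\ge5$, Lemma 2(c) and Proposition 5 show that each of
$$d(y,z)-r-b_v(y),\qquad\log\frac{\Theta(y,z)}{\Theta(x,z)}-hb_v(y),\qquad a_j(y,z)-\alpha_j(d(y,z))$$
is $O(e^{-\delta r})$. Use $|e^{-r^2/4\tau}|\le1$ and the mean value theorem, and absorb powers of $r$ into the exponential. This gives
$$|\partial_\tau^k(K_\tau^y-\widetilde K_\tau^y)(z)|\le C|\tau|^{-n/2-2k-1}e^{-\delta r}\Theta(x,z)^{-1/2}.$$
For $r\le5$, both $\partial_\tau^kK^y_\tau$ and $\partial_\tau^k\widetilde K^y_\tau$ are $O(|\tau|^{-n/2-2k})$. Hence
$$\|\partial_\tau^k(K_\tau^y-\widetilde K_\tau^y)\|\le C|\tau|^{-n/2-2k-1}.\tag{8}$$

Now let $t\le1$ and $T=t^\varepsilon$, where $\varepsilon=(n/2+2k+1)^{-1}$. Choose $N>n$ with $\varepsilon N\ge k+n/4$. Then (7) and (8) give
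$$\|\partial_\tau^kp_\tau^y-\partial_\tau^k\widetilde K_\tau^y\|\le C/t.$$

*Step 3: unitarity.* Since $e^{iT\Delta}$ is unitary,
$$\Delta^{2k}p_{2t}(x,y)=\langle\partial_\tau^kp_\tau^y,\partial_\tau^kp_\tau^x\rangle.$$
On the other hand, polar coordinates about $x$ give
$$\operatorname{Re}\langle\partial_\tau^k\widetilde K_\tau^y,\partial_\tau^k\widetilde K_\tau^x\rangle=f_{\psi_t}(y),\qquad\psi_t(b)=\operatorname{Re}\int_{\mathbb R}\partial_\tau^kg_\tau(r+b)\,\overline{\partial_\tau^kg_\tau(r)}\,dr.$$
The function $\psi_t$ is even. By Step 2 and (7), the difference $F_t=\Delta^{2k}p_{2t}(x,\cdot)-f_{\psi_t}$ satisfies
$$\|F_t\|_{C^0(B_1)}\le Ct^{-k-n/4-1}.$$

Gaussian integration and Cauchy's estimate give $\|\partial_r^l\partial_\tau^kg_\tau\|_{L^2}\le C_lt^{-n/4-k-l}$. With (F3), this gives $\|F_t\|_{C^l(B_1)}\le C_lt^{-A-l}$, where $A$ does not depend on $l$. Use the interpolation inequality
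$$\|F\|_{C^m}\le C\|F\|_{C^0}^{1-m/l}\|F\|_{C^l}^{m/l}$$
with $l$ large. We obtain $\|F_t\|_{C^m(B_1)}\le Ct^{-k-n/4-m-2}$.

By Lemma 6, $PF_t-(Q(\Delta)F_t)(x)=E^{(2k)}(2t)$. This proves (6). ∎

If $Q\ne0$, then $\deg Q\ge1$, and (5) contains the power $t^{-n/2-\deg Q}$. Proposition 7 excludes this. So $Q=0$, and the proposition then gives
$$Pu_0=0,\qquad\text{and}\qquad Pu_j=0\ \text{ for all }j\text{ if }n\text{ is odd}.$$

In normal coordinates $u_0=1+\frac1{12}\operatorname{Ric}(\xi,\xi)+O(|\xi|^3)$. Taking $m=2$ shows that the trace-free Ricci tensor vanishes at the arbitrary point $x$. So $M$ is Einstein, by Schur's lemma if $n\ge3$ and by (1) if $n=2$. The next lemma completes the proof of Theorem B.

**Lemma 8.** *Suppose $M$ is Einstein and $Pu_j=0$ for all $j$, all $x$ and all harmonic functionals $P$ at $x$. Then $M$ is harmonic.*

*Proof.* Work with Taylor series in normal coordinates $\xi$ at $x$. Let $\mathcal R$ be the ring of series in $|\xi|^2$, let $\mathfrak m^k$ be the series of order at least $k$, and let $\Delta_0$ be the Euclidean Laplacian.

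Suppose $\ell=\log u_0\notin\mathcal R$. Let $\ell_m$ be its first nonradial homogeneous term, of degree $m$. For $F\in\mathcal R$,
$$\Delta F=\Delta_0F-2(\rho Z\ell)\,F'(\rho)/\rho\in\mathcal R+\mathfrak m^m.$$
For $F\in\mathfrak m^k$ we have $\Delta F-\Delta_0F\in\mathfrak m^{k-1}$. The operator $\rho Z$ multiplies a homogeneous term by its degree. So induction in (3) gives, for $2j<m$,
$$u_j\in\mathcal R+c_j\Delta_0^j\ell_m+\mathfrak m^{m-2j+1},\qquad c_0=1,\quad c_j=\frac{c_{j-1}}{m-j}.$$

Write $\ell_m=\sum_j|\xi|^{2j}Y_{m-2j}$, with $Y_i$ harmonic of degree $i$. Some $Y=Y_{m-2j}$ with $2j<m$ is nonzero. The harmonic component of $\Delta_0^j\ell_m$ is a positive multiple of $Y$. Hence $Y(\partial)u_j(0)$ is a positive multiple of $Y(\partial)Y>0$, a contradiction.

So $u_0$ has a radial Taylor series. Einstein metrics are analytic in normal coordinates [DK]. Therefore $\Theta$, and with it $\Delta\rho=Z\log\Theta$, is radial near $x$. ∎

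## 5. Proof of Theorem A

**The case $h=0$.** Split off the Euclidean de Rham factor. The remaining factor is again homogeneous and asymptotically harmonic with $h=0$. Suppose it is not a point, and write it as a solvable group $S$ by (F1).

The weights of the adjoint representation vanish on $\mathfrak n$. So by (F1) they are purely imaginary. Lie's theorem gives a common eigenvector $X_1+iX_2\in\mathfrak s_{\mathbb C}$, and we may assume $X_1\ne0$. The orbit $\operatorname{Ad}(S)X_1$ is a point or an ellipse.

The right invariant Killing field $X$ generated by $X_1$ has length $|\operatorname{Ad}(g^{-1})X_1|$ at $g$, so its length attains a maximum. By Bochner's formula and (1),
$$\tfrac12\Delta|X|^2=|\nabla X|^2-\operatorname{Ric}(X,X)\ge|\nabla X|^2.$$
The maximum principle shows that $X$ is parallel. This contradicts the absence of a Euclidean factor. Hence $M$ is flat.

**The case $h>0$.** By (F1), $\mathfrak s=\mathbb RH\oplus\mathfrak n$ with $H$ a unit normal to $\mathfrak n$. Put $A=\operatorname{ad}_H|_{\mathfrak n}$.

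*Claim: the eigenvalues of $A$ on $\mathfrak n/[\mathfrak n,\mathfrak n]$ have real parts that are all positive or all negative.*

These are the eigenvalues of $A^T$ on the invariant subspace $\mathfrak v=\mathfrak n\cap[\mathfrak n,\mathfrak n]^\perp$. If the claim fails, there is a nonzero $X\in\mathfrak v$ for which $t\mapsto|e^{tA^T}X|^2$ is periodic or proper. This function has a minimum. After translating and scaling, the minimum is at $t=0$ and $|X|=1$. Thus
$$\langle AX,X\rangle=0,\qquad\kappa:=\langle(A+A^T)X,A^TX\rangle\ge0.$$

In the left trivialization, the velocity $p=aH+Y$ of a geodesic satisfies $\dot p=\operatorname{ad}_p^Tp$. Explicitly,
$$\dot a=-\langle AY,Y\rangle,\qquad\dot Y=aA^TY+(\operatorname{ad}_Y|_{\mathfrak n})^TY.$$
The operators $(\operatorname{ad}_Y|_{\mathfrak n})^T$ vanish on $\mathfrak v$. So $p\equiv X$ is a solution, and the linearization at this solution is
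$$\dot a=-\langle(A+A^T)X,Y\rangle,\qquad\dot Y=aA^TX+(\operatorname{ad}_X|_{\mathfrak n})^TY.$$

The span of $H$ and $A^TX$ is invariant under this linear system, and the eigenvalues on it satisfy $\lambda^2=-\kappa\le0$. On the quotient the system is nilpotent, because $\mathfrak n$ is nilpotent. So all its solutions $\eta(t)$ grow at most polynomially.

A left-trivialized Jacobi field along $\exp(tX)$ satisfies $\dot J=-[X,J]+\eta$ for such an $\eta$. Since $\operatorname{ad}_X$ is nilpotent, every Jacobi field grows at most polynomially. But the Jacobi tensor with $J'=U_-J$ and $J(0)=\mathrm{id}$ has determinant $e^{ht}$. This contradiction proves the claim.

Replace $H$ by $-H$ if necessary. The eigenvalues of $A$ on $\mathfrak n$ are sums of its eigenvalues on $\mathfrak n/[\mathfrak n,\mathfrak n]$, so they all have positive real part. By Heintze's theorem [He], a solvable group with this property and with $\operatorname{codim}\mathfrak n=1$ has a left invariant metric of negative curvature.

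Any two left invariant metrics are bi-Lipschitz, so $M$ is Gromov hyperbolic. By (F2) it has rank one, and by Theorem B it is Einstein. Heber's theorem [H, Theorem 1.1] now gives Theorem A. ∎

## 6. Nonpositive curvature: uniform convexity

For harmonic manifolds, the rank statement below is due to Knieper [K]. The proof uses parallel sets as in [BBE], and the determinant computation of [HKS].

**Proposition 9.** *Suppose $M$ has nonpositive curvature. If $h=0$, it is flat. If $h>0$, then $U\ge c>0$ on $SM$, and in particular $M$ has rank one.*

*Proof.* We have $0\le U\le h$, so Lemma 1 applies by (1). If $h=0$, then $U=0$, and the Riccati equation gives $R=0$.

Let $h>0$. Let $p\ge1$ be the maximal rank of $D$, and let $\sigma(v)$ be the $p$-th elementary symmetric function of the eigenvalues of $D(v)$.

Recall that norms of Jacobi fields are convex. The *stable* fields, meaning the solutions of $J'=-U_+J$, are the perpendicular Jacobi fields bounded on $[0,\infty)$. The space $\ker D(v)$ consists of the initial values of the parallel perpendicular Jacobi fields.

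*Step 1: $\sigma$ is flow invariant and uniformly continuous.* On the parallel bundle $(\ker D)^\perp$ along a geodesic we have $D'=DU_+-U_-D$. So the determinant of $D$ on that bundle has logarithmic derivative $h-h=0$. This gives flow invariance.

Let $J$ be stable with $|J(0)|=1$, and put $f(t)=\langle(U_{r-t}(\dot\gamma)-U_+)J,J\rangle$ for $0\le t<r$. By (2) and $|J|\le1$, we have $f'\ge f^2$. Hence $f(0)\le1/r$, that is, $0\le U_r-U\le1/r$. Each $U_r$ is uniformly continuous by Lemma 1, so $U$ and $\sigma$ are too.

*Step 2: if $\sigma(v)=\sigma_0>0$, then $U(v)\ge c(\sigma_0)>0$ on $(\ker D(v))^\perp$.* Since $D\le2h$, the nonzero eigenvalues of $D$ along $\gamma_v$ are bounded below in terms of $\sigma_0$. For stable $J\perp\ker D$, formula (2) gives $\langle DJ,J\rangle'=-|DJ|^2$. So $|J(t_0)|\le|J(0)|/2$ for some $t_0=t_0(\sigma_0)$. Convexity of $|J|$ then gives $\langle U(v)J(0),J(0)\rangle\ge|J(0)|^2/(2t_0)$.

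*Step 3: a foliation.* Fix $v\in S_x$ with $\sigma(v)>0$, and put $V=-\nabla b_v$. In nonpositive curvature, two fixed points subtend an angle tending to zero at a point going to infinity. So the argument for (4) shows that $\sigma(V)$ is constant on $M$. By Step 2 and Lemma 1,
$$\mathcal F=\ker\nabla^2b_v=\mathbb RV\oplus\ker D(V)$$
is a smooth distribution of dimension $n-p$ whose orthogonal projection has bounded covariant derivative.

Let $X$ be a section of $\mathcal F$, so that $\nabla_XV=0$. We have $\langle R(V,X)X,V\rangle=0$, and hence $R(V,X)X=0$ by nonpositivity. Since $\nabla V$ is symmetric, for every $Y$
$$-\langle\nabla_{\nabla_XX}V,Y\rangle=\langle\nabla^2_{X,Y}V,X\rangle=\langle\nabla^2_{Y,X}V,X\rangle+\langle R(X,Y)V,X\rangle=0.$$
Thus $\nabla_XX\in\mathcal F$, and geodesics initially tangent to $\mathcal F$ stay tangent to it.

Call $y$ and $y'$ equivalent if $\gamma_{V(y)}$ and $\gamma_{V(y')}$ stay at bounded distance on all of $\mathbb R$. Points on a curve tangent to $\mathcal F$ are equivalent, because the corresponding variation fields are parallel. Conversely, by the flat strip theorem, every point equivalent to $y$ lies in $\exp_y\mathcal F_y$. So each class equals $\exp_y\mathcal F_y$ for each of its points $y$. The classes therefore form a totally geodesic foliation tangent to $\mathcal F$.

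*Step 4: $p=n-1$.* For $u\in\mathcal F$ define $T_u\in\operatorname{End}(\mathcal F^\perp)$ by $T_uY=(\nabla_Y\tilde u)^\perp$, where $\tilde u$ is any section of $\mathcal F$ extending $u$. Then $T_u$ is linear in $u$, $\|T_u\|\le C|u|$, and $T_V=-U(V)\le-c$ on $\mathcal F^\perp$.

Along a geodesic $\gamma$ in a leaf, $T_{\dot\gamma}$ solves the Riccati equation on $\mathcal F^\perp$. To see this, extend $\dot\gamma$ locally to a geodesic vector field tangent to the leaves, and project the Riccati equation for its covariant derivative. So the solutions of $Y'=T_{\dot\gamma}Y$ are Jacobi fields.

Let $u\in\mathcal F_x$ be a unit vector close to $v$. Since $V$ is parallel along leaves, $|\dot\gamma_u-V|$ is constant and small. These Jacobi fields along $\gamma_u$ therefore decay, so they are stable. Hence $U(u)=-T_u$ on $\mathcal F_x^\perp$, and this restriction is invertible.

Since $U(u)$ is symmetric and $\operatorname{rank}U(u)\le\operatorname{rank}D(u)\le p=\dim\mathcal F_x^\perp$, it follows that
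$$h=\operatorname{tr}U(u)=-\operatorname{tr}T_u.$$
A linear function of $u$ cannot be a nonzero constant on an open subset of a sphere of positive dimension. So $\dim\mathcal F=1$ and $p=n-1$.

By (F2), $\sigma=\det D$ is a positive constant. Step 2 finishes the proof. ∎

## 7. Proof of Theorem C

By Proposition 9 we may assume $U\ge c>0$. Then Sections 3 and 4 apply, and $W\ge c$. We will show that $E(t)\equiv0$. Since $Q=0$, formula (5) then gives $Pu_j=0$ for all $j$, and Lemma 8 shows that $M$ is harmonic.

Steps 3 and 4 below adapt the classical Rellich identity and radiation estimate of scattering theory.

The operator $L=-\Delta-h^2/4$ is nonnegative, because it annihilates the positive function $e^{-hb_v/2}$. For $\operatorname{Re}\zeta>0$ put $s=\zeta+h/2$ and $\mu=s(s-h)$, so that $L+\zeta^2=\mu-\Delta$. For $f\in C_c^\infty(B_1)$ and $v\in S_x$, define
$$y_f=(L+\zeta^2)^{-1}f,\qquad w_f(r,v)=e^{\zeta r}(\Theta^{1/2}y_f)(\gamma_v(r)),\qquad\hat f(\zeta,v)=\int_Me^{-sb_v}f.$$
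Norms of $w_f$ and its derivatives are taken in $L^2(S_x,dv)$ at fixed $r$. Gradients refer to the metric of $M$.

**Step 1: large real $s$.** Let $G$ be the kernel of $(\mu-\Delta)^{-1}$. Since $\Delta\rho\ge h$, the function $e^{-s\rho}$ is a supersolution, so $0<G\le Ce^{-s\rho}$ on $\{\rho\ge1\}$. By elliptic estimates, the symmetric function $\varphi=e^{s\rho}G$ is tame and lies in $\mathcal B$. With $\mathcal D=\Delta-2sZ$, it satisfies
$$\mathcal D\varphi=s(\Delta\rho-h)\varphi\in\mathcal N.$$

Write $\nabla^\perp$ for the gradient along spheres. Bochner's formula gives
$$\tfrac12\mathcal D|\nabla\varphi|^2\ge\tfrac1n(\Delta\varphi)^2+2sc|\nabla^\perp\varphi|^2-h^2|\nabla\varphi|^2-Ce^{-\delta\rho}.$$
Since $\Delta\varphi\in2sZ\varphi+\mathcal N$, for large $s$ we get $(\mathcal D-1)|\nabla\varphi|^2\ge-Ce^{-\delta\rho}$.

For small $\eta>0$ we have $(\mathcal D-1)e^{\pm\eta\rho}\le-\frac12e^{\pm\eta\rho}$. The maximum principle gives $|\nabla\varphi|^2\le Ce^{-\eta\rho}+\epsilon e^{\eta\rho}$ for every $\epsilon>0$. Thus $Z\varphi\in\mathcal N$, and Lemma 4 gives $\varphi\in\mathbb R+\mathcal N$.

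With Lemma 2(c) and Proposition 5, this yields
$$w_f(\infty):=\lim_{r\to\infty}w_f(r,\cdot)=\Gamma(\zeta)\hat f(\zeta,\cdot)\quad\text{in }L^2(S_x),\tag{9}$$
where the scalar $\Gamma(\zeta)$ does not depend on $f$.

**Step 2: (9) holds whenever $\operatorname{Re}\zeta>0$.** We have
$$(L+\zeta^2)^{-1}=\zeta^{-1}\int_0^\infty e^{-\zeta t}\cos(t\sqrt L)\,dt.$$
Finite propagation speed gives $\|y_f\|_{L^2(\rho\ge r)}\le Ce^{-r\operatorname{Re}\zeta}$. Elliptic estimates then give
$$\sup_{r\ge2}\,(\|w_f\|+\|\nabla w_f\|)<\infty,\tag{10}$$
locally uniformly in $\zeta$.

By Vitali's theorem, $w_f(\infty)$ exists and is holomorphic on the whole half-plane. The identity $w_f(\infty)\otimes\hat g=\hat f\otimes w_g(\infty)$ holds for large real $\zeta$, and hence everywhere. For each $\zeta$ some $g$ has $\hat g(\zeta,\cdot)\ne0$. This gives (9).

In Steps 3 and 4, $\zeta=\epsilon+i\lambda$ with $0<\epsilon\le h/4$ and $\lambda$ in a fixed bounded interval. The estimates are uniform in such $\zeta$. Note that $|\mu|\ge3h^2/16$.

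**Step 3: local bounds.** Write $u=y_f$. Let $b$ be a Busemann function. The operator $X=\langle\nabla b,\nabla\,\cdot\,\rangle+h/2$ is skew-symmetric, and integration by parts gives
$$\int_M\nabla^2b(\nabla u,\nabla\bar u)=\operatorname{Re}\langle-\Delta u,Xu\rangle\le|\langle Xf,u\rangle|+|\operatorname{Im}\mu|\,\|u\|\,\|Xu\|.$$
From $\|\nabla u\|^2+\mu\|u\|^2=\langle f,u\rangle$ we obtain
$$|\operatorname{Im}\mu|\,(\|u\|^2+\|\nabla u\|^2)\le C|\langle f,u\rangle|.$$

On any fixed ball $B_r$ with $r\ge1$, some finite sum of Hessians of Busemann functions is uniformly positive definite. Hence
$$\|\nabla u\|^2_{L^2(B_r)}\le C\|u\|_{L^2(B_1)}.$$
Test $\mu u=f+\Delta u$ against a fixed bump function and use Poincaré's inequality. This gives
$$\|u\|_{L^2(B_r)}\le C(1+\|\nabla u\|_{L^2(B_r)}).$$
So $u$ is uniformly bounded in $H^1(B_r)$. By ellipticity it is uniformly bounded in $C^1$ on compact sets.

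**Step 4: uniform convergence in (9).** For $r\ge2$, the function $w=w_f$ satisfies
$$w''-2\zeta w'-\Lambda_rw+V_0w=0.$$
Here $\Lambda_r$ is the operator of the quadratic form $\|\nabla^\perp w\|^2$ on $L^2(S_x,dv)$, and $V_0=\Theta^{1/2}\Delta\Theta^{-1/2}+h^2/4$. By Proposition 5, $V_0\in\mathcal N$.

Put $\mathcal E=\|w'\|^2-\|\nabla^\perp w\|^2$. Then
$$\begin{aligned}\mathcal E'&=4\epsilon\|w'\|^2+2\int_{S_x}W(\nabla^\perp w,\nabla^\perp\bar w)\,dv-2\operatorname{Re}\langle V_0w,w'\rangle\\&\ge4\epsilon\|w'\|^2+2c\|\nabla^\perp w\|^2-Ce^{-\delta r}\|w\|\,\|w'\|.\end{aligned}$$
For each fixed $\zeta$, this and (10) show that $\|\nabla w\|^2$ is integrable in $r$. So $\mathcal E(r_i)\to0$ along a sequence $r_i\to\infty$.

Let $\eta=\min(c,\delta/2)$ and $\omega=\min(e^{\eta r},e^{\eta r_*})$, for a large parameter $r_*$. Then
$$(\omega\mathcal E)'\ge\omega'\|\nabla w\|^2-Ce^{-\delta r/2}\|w\|\,\|w'\|.$$
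Integrate over $[r_0,r_i]$, let $i\to\infty$, and then let $r_*\to\infty$. By (10), the quantity $I^2=\int_{r_0}^\infty e^{\eta r}\|\nabla w\|^2dr$ is finite. Since $\int_{r_0}^\infty\|w'\|\,dr\le\eta^{-1/2}I$, we get
$$\eta I^2\le e^{\eta r_0}|\mathcal E(r_0)|+Ce^{-\delta r_0/2}(\|w(r_0)\|+I)\,I,$$
with $C$ independent of $\zeta$ and $r_0$.

Fix $r_0$ large enough to absorb the term in $I^2$. Step 3 then bounds $I$ uniformly. Therefore
$$\|w_f(\infty)\|\le C,\qquad\|w_f(r)-w_f(\infty)\|\le Ce^{-\eta r/2}\quad(r\ge r_0).\tag{11}$$
Taking $f$ to be a bump function concentrated near $x$ shows that $\Gamma$ is uniformly bounded too.

**Step 5: the Plancherel formula.** Polar coordinates, Step 3, (9) and (11) give
$$2\epsilon\langle y_f,y_g\rangle_{L^2(M)}=|\Gamma(\zeta)|^2\langle\hat f(\zeta,\cdot),\hat g(\zeta,\cdot)\rangle+O(\epsilon).$$
For every $\sigma\ge0$, the probability measures
$$\frac{4\epsilon\lambda^2\,d\lambda}{\pi|\sigma^2+(\epsilon+i\lambda)^2|^2}\quad\text{on }[0,\infty)$$
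converge to $\delta_\sigma$ as $\epsilon\to0$. So for real $F\in C_c[0,\infty)$ the spectral theorem gives
$$\langle F(\sqrt L)f,g\rangle=\lim_{\epsilon\to0}\int_0^\infty F(\lambda)\,\frac{4\epsilon\lambda^2}\pi\,\langle y_f,y_g\rangle\,d\lambda.$$

Let $\nu\in L^\infty_{\rm loc}[0,\infty)$ be a local weak-$*$ limit of $\frac2\pi\lambda^2|\Gamma(\epsilon+i\lambda)|^2$ along a sequence $\epsilon\to0$. Then for all $f,g\in C_c^\infty(B_1)$,
$$\langle F(\sqrt L)f,g\rangle=\int_0^\infty F(\lambda)\nu(\lambda)\int_{S_x}\hat f(i\lambda,v)\,\overline{\hat g(i\lambda,v)}\,dv\,d\lambda.$$

This identifies the smooth real kernel $k_F$ of $F(\sqrt L)$ on $B_1\times B_1$. Set one variable equal to $x$ and take real parts. We obtain
$$k_F(x,\cdot)=f_\psi\in\mathcal S_x,\qquad\psi(b)=\int_0^\infty F(\lambda)\nu(\lambda)\cos(\lambda b)\,d\lambda.$$
By Lemma 6, $Pk_F(x,\cdot)=(Q(\Delta)k_F(x,\cdot))(x)$.

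Finally, let $F$ increase to $e^{-t(\lambda^2+h^2/4)}$ through compactly supported cutoffs. Then $\Delta^lk_F(x,\cdot)\to\Delta^lp_t(x,\cdot)$ in $L^2$ for every $l$, so the kernels converge in $C^\infty_{\rm loc}$. Hence $E(t)=0$, and Theorem C follows. ∎

## References

[A] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[Az] R. Azencott et al., *Géodésiques et diffusions en temps petit*, Astérisque 84–85 (1981).

[B] P. Bérard, *On the wave equation on a compact Riemannian manifold without conjugate points*, Math. Z. 155 (1977).

[BA] G. Ben Arous, *Développement asymptotique du noyau de la chaleur hypoelliptique hors du cut-locus*, Ann. Sci. ÉNS 21 (1988).

[BBE] W. Ballmann, M. Brin, P. Eberlein, *Structure of manifolds of nonpositive curvature I*, Ann. of Math. 122 (1985).

[BBG] P. Bérard, G. Besson, S. Gallot, *Embedding Riemannian manifolds by their heat kernel*, GAFA 4 (1994).

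[BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, GAFA 5 (1995).

[BFL] Y. Benoist, P. Foulon, F. Labourie, *Flots d'Anosov à distributions stable et instable différentiables*, J. Amer. Math. Soc. 5 (1992).

[BKP] K. Biswas, G. Knieper, N. Peyerimhoff, *The Fourier transform on harmonic manifolds of purely exponential volume growth*, arXiv:1905.04112.

[DK] D. DeTurck, J. Kazdan, *Some regularity theorems in Riemannian geometry*, Ann. Sci. ÉNS 14 (1981).

[FL] P. Foulon, F. Labourie, *Sur les variétés compactes asymptotiquement harmoniques*, Invent. Math. 109 (1992).

[H] J. Heber, *On harmonic and asymptotically harmonic homogeneous spaces*, GAFA 16 (2006); arXiv:math/0409347.

[He] E. Heintze, *On homogeneous manifolds of negative curvature*, Math. Ann. 211 (1974).

[HKS] J. Heber, G. Knieper, H. Shah, *Asymptotically harmonic spaces in dimension 3*, Proc. AMS 135 (2007).

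[K] G. Knieper, *New results on noncompact harmonic manifolds*, Comment. Math. Helv. 87 (2012).

[KP] G. Knieper, N. Peyerimhoff, *Geometric properties of rank one asymptotically harmonic manifolds*, J. Differential Geom. 100 (2015); numbering as in arXiv:1307.0629.

[KP2] G. Knieper, N. Peyerimhoff, *Harmonic functions on rank one asymptotically harmonic manifolds*, J. Geom. Anal. 26 (2016).

[KPS] J. Kim, J. H. Park, H. Shah, *Asymptotically harmonic manifolds of dimension 3 with minimal horospheres*, arXiv:2309.02226.

[M] S. Molchanov, *Diffusion processes and Riemannian geometry*, Russian Math. Surveys 30 (1975).

[N] Y. Nikolayevsky, *Two theorems on harmonic manifolds*, Comment. Math. Helv. 80 (2005).

[S] H. Shah, *Geometry of asymptotically harmonic manifolds with minimal horospheres*, arXiv:1703.00341.

[SS] V. Schroeder, H. Shah, *On 3-dimensional asymptotically harmonic manifolds*, Arch. Math. 90 (2008).

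[Z] A. Zimmer, *Compact asymptotically harmonic manifolds*, J. Mod. Dyn. 6 (2012).
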